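\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bW}{\overline{W}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\hP}{\widehat{\Phi}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\re}{\operatorname{Re}}

\title[Riemann solutions of arbitrary amplitude]{Time-asymptotic stability of Riemann solutions of arbitrary amplitude for Navier--Stokes--Fourier equations}
\author{Claude}
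\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one-dimensional Navier--Stokes--Fourier system for an ideal polytropic gas whose viscosity and heat conductivity may depend on the state. We prove that every Riemann solution without vacuum, once its waves have separated, is time-asymptotically stable under small $H^1$ perturbations, up to shifts of the shocks, provided only that each viscous shock is spectrally stable on its own. The shocks, the contact discontinuity and the rarefactions may all be arbitrarily strong. Conversely, the stability estimate fails if one shock has an eigenvalue of positive real part. The proof combines a time-integrated form of $a$-contraction, valid for strong shocks, with a separation of sound and entropy waves inside a strong contact layer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Lagrangian coordinates, a viscous and heat-conducting gas on the line obeys the Navier--Stokes--Fourier (NSF) system
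\begin{equation}\label{NSF}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\tau_x, &&\tau=b\,u_x,\quad b=\mu/v,\\
&c_v\theta_t+pu_x=q_x+\tau u_x,\qquad &&q=k\,\theta_x,\quad k=\kappa/v.
\end{aligned}\right.
\end{equation}
Here $v>0$ is the specific volume, $u$ the velocity and $\theta>0$ the temperature. The gas is ideal and polytropic:
\[
p=\frac{R\theta}{v},\qquad c_v=\frac{R}{\gamma-1},\qquad c_p=\gamma c_v,\qquad R>0,\quad\gamma>1 .
\]
The viscosity $\mu$ and the heat conductivity $\kappa$ are arbitrary smooth positive functions of $(v,\theta)$. We put $W=(v,u,\theta)$, abbreviate \eqref{NSF} as $W_t=\cF(W)$, and prescribe far-field states $W_\pm$.

One expects the solution to be described for large time by the Riemann solution of the Euler system ($\mu=\kappa=0$) with data $W_\pm$. The characteristic speeds are $\lambda_1=-\sqrt{\gamma p/v}$, $\lambda_2=0$ and $\lambda_3=-\lambda_1$. The Riemann solution is free of vacuum precisely when
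\begin{equation}\label{novac}
u_+-u_-<\frac{2}{\gamma-1}\big(\sqrt{\gamma p_-v_-}+\sqrt{\gamma p_+v_+}\big).
\end{equation}
It then consists of a $1$-wave from $W_-$ to a state $W_*$, a contact discontinuity from $W_*$ to a state $W^*$ with $u^*=u_*$ and $p^*=p_*$, and a $3$-wave from $W^*$ to $W_+$. Each outer wave is a Lax shock or a rarefaction, and we count a wave of zero strength as a rarefaction. Let $\cI\subset\{1,3\}$ be the set of shocks and let $\sigma_i$ be their speeds.

Each wave has a viscous counterpart, recalled in Section \ref{sec:pre}: a traveling wave $\tW_i(x-\sigma_it)$, a smooth rarefaction $W_i^R(t,x)$, or a viscous contact wave $W^C(t,x)$. Given shifts $X_i(t)$, $i\in\cI$, the composite wave is
\begin{equation}\label{comp}
\bW=W_1+W_2+W_3-W_*-W^*,\qquad W_2=W^C,\qquad
W_i=\begin{cases}\tW_i(y_i),& i\in\cI,\\ W_i^R,& i\in\{1,3\}\setminus\cI,\end{cases}
\end{equation}
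where $y_i=x-\sigma_it-X_i(t)$.

Single waves are well understood. The stability of weak viscous shocks was established in \cite{MN85,KM85,G86,LZ15}. Mascia and Zumbrun \cite{MZ04} proved that a shock of any amplitude is stable under small localized perturbations if it is spectrally stable. Rarefactions of any strength are treated in \cite{MN86,NYZ04}, and weak contact waves in \cite{HXY08}.

For composite waves of the NSF system, Huang and Matsumura \cite{HM09} treated two weak shocks of comparable strength, and Huang, Li and Matsumura \cite{HLM10} treated a weak contact wave with rarefactions. The method of $a$-contraction with shifts \cite{LV11,KV16,KV21} then allowed Kang, Vasseur and Wang \cite{KVW23,KVW25} to combine a shock with a rarefaction and a contact wave. Following the barotropic result \cite{HKK23}, Huang and Lee \cite{HL25} proved the stability of two shocks of independent small strengths together with a weak contact wave. Later work gives decay rates \cite{C26} and an inflow version in which the rarefaction may be large \cite{HKLO26}. For the barotropic system, see \cite{Ch21} for two separated strong shocks and \cite{ZZ26} for large perturbations of a weak shock.

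In all these results on composite NSF waves the shocks and the contact wave are weak, and the proofs depend on it. The viscous $a$-contraction method reduces a weak shock to a Burgers-type Poincar\'e inequality. Blochas and Cheng \cite{BC25} showed that the contraction can fail for strong barotropic shocks. The terms created by the contact wave are of critical size, and they are absorbed by using its small strength. In this paper we remove all restrictions on the strengths.

\subsection{Main result}
Let $\cL_i=\sigma_i\pa_y+\cF'(\tW_i)$ be the linearization of \eqref{NSF} at a shock profile in its own frame, acting in $L^2(\R;\mathbb C^3)$ with domain $H^1\times H^2\times H^2$. We call $\tW_i$ \emph{spectrally stable} if the spectrum of $\cL_i$ meets $\{\re\lambda\ge0\}$ only at $\lambda=0$. Apart from the origin, that half-plane can contain only eigenvalues \cite{HZ02,MZ04}. We write $\|\cdot\|$ for the norm of $L^2(\R)$, and
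\[
\Phi=W-\bW=(\phi,\psi,\zeta),\qquad \hP=(\psi,\zeta).
\]

\begin{theorem}\label{thm:main}
Let $W_\pm$ be any states satisfying \eqref{novac}, and suppose that $\tW_i$ is spectrally stable for each $i\in\cI$. Then there are $\e_0,T_0,C>0$ with the following property. Let $t_0\ge T_0$, and prescribe
\[
W(t_0,\cdot)=\bW(t_0,\cdot)+\Phi_0,\qquad X_i(t_0)=0,\qquad \|\Phi_0\|_{H^1}\le\e_0 .
\]
Then \eqref{NSF} has a unique strong solution for all $t\ge t_0$, and there are $C^1$ shifts $X_i$ such that $\Phi\in C([t_0,\infty);H^1)$ and
\begin{equation}\label{mainest}
\sup_{t\ge t_0}\|\Phi\|_{H^1}^2+\int_{t_0}^\infty\Big(\|\Phi_x\|^2+\|\hP_{xx}\|^2+\sum_{i\in\cI}|\dot X_i|^2\Big)dt\le C\big(\|\Phi_0\|_{H^1}^2+t_0^{-1/2}\big).
\end{equation}
Moreover,
\begin{equation}\label{asym}
\lim_{t\to\infty}\ \sup_{x\in\R}|W(t,x)-\bW(t,x)|=0,\qquad \lim_{t\to\infty}\dot X_i(t)=0 .
\end{equation}
\end{theorem}

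\begin{theorem}\label{thm:conv}
If some $\cL_i$ has an eigenvalue with positive real part, then there are no constants $\e_0,T_0,C$ for which all the data above admit a global solution and absolutely continuous shifts satisfying \eqref{mainest}.
\end{theorem}

\begin{remark}\rm
Thus the interaction of strong waves in an ideal gas creates no instability of its own. Except in the borderline case of nonzero imaginary eigenvalues, which we do not decide, the stability of a Riemann solution is settled by its shocks one at a time. In particular, no Evans function condition at $\lambda=0$, no $L^1$ condition and no zero-mass condition is imposed.
\end{remark}

\begin{remark}\rm
We do not prove spectral stability here. The hypothesis is empty if there is no shock, and it holds for all sufficiently weak shocks \cite{HZ02}. In these cases Theorem \ref{thm:main} is unconditional, with contact and rarefaction waves of any strength. For strong shocks and constant coefficients, the hypothesis has been checked numerically over a wide range of gases and Mach numbers \cite{HLZ09}; see \cite{H26} for recent analytic results on strong layers.
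\end{remark}

\begin{remark}\rm
The condition $t_0\ge T_0$ means that the waves start apart and that the contact wave and the rarefactions have spread. It replaces the smallness of the strengths: when strong layers overlap, \eqref{comp} solves \eqref{NSF} only up to an error of order one. We make no claim about large perturbations.
\end{remark}

\begin{remark}\rm
In \eqref{asym} the smooth rarefactions may be replaced by the exact fans. The functions $W(t_0+t/\nu,x/\nu)$ solve \eqref{NSF} with coefficients $\nu\mu$ and $\nu\kappa$. As $\nu\to0$ they converge to the Riemann solution, locally uniformly in $\{t>0\}$ away from its discontinuities. So every Riemann solution covered by Theorem \ref{thm:main} is a vanishing dissipation limit for all time.
\end{remark}

\subsection{Main ideas}
As in \cite{KVW25,HL25}, we use the relative entropy weighted by the temperature, with one shift for each shock. Two new arguments replace the smallness of the waves.

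The first concerns the shocks. We give the upstream side a large weight, as in the inviscid theory \cite{LV11,KV16}. The resulting quadratic form need not have a sign. However, it has the right sign on the stationary solutions of the linearized equation, because there it reduces to the inviscid boundary flux. Spectral stability, together with a causal filter in time, shows that near the shock the perturbation is almost stationary, with an error that is a small fraction of the total dissipation. This yields the contraction after integration in time, without any Green function bounds.

The second concerns the contact wave. A strong shock leaves behind entropy waves that are as large as the incoming sound. These later enter the diffusing contact layer, where their relative entropy can grow. We therefore split the relative entropy exactly into an acoustic part and an entropy part. Sound crosses the layer too quickly to be amplified. The entropy part solves a scalar diffusion equation up to controllable errors. A weight built from a forward solution and a backward supersolution makes that equation dissipative for every strength.

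Section \ref{sec:pre} describes the three waves. Section \ref{sec:ap} states the a priori estimate and deduces Theorem \ref{thm:main}. Sections \ref{sec:zero} and \ref{sec:high} contain the zeroth order and higher order estimates. Section \ref{sec:lin} proves two lemmas on a single shock and Theorem \ref{thm:conv}.

\section{Preliminaries}\label{sec:pre}

Throughout, $t\ge1$. The constants $c,C$ depend only on $W_\pm$ and the gas, and $c_0>0$ is a fixed small constant.

\subsection{Viscous shock wave}
With $U=(v,u,c_v\theta+u^2/2)$, system \eqref{NSF} has the conservative form $U_t+f(U)_x=(B(U)U_x)_x$. A profile of speed $\sigma$ solves
\begin{equation}\label{profile}
\sigma U-f(U)+B(U)U'=\text{const}.
\end{equation}
The first component is algebraic. Eliminating $v$ leaves a planar system for $(u,\theta)$.

\begin{lemma}[\cite{Gi51}]\label{lem:shock}
Every Lax shock has a profile $\tW$, unique up to translation. For a $1$-shock, $W_-$ is an unstable node and $W_*$ is a saddle of the planar system, and both are hyperbolic. Hence $\tW$ and all its derivatives approach their limits at the rate $O(e^{-2c_0|y|})$.
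\end{lemma}

The reflection $(x,u)\mapsto(-x,-u)$ exchanges $1$-shocks and $3$-shocks.

\subsection{Viscous contact wave}
Let $D(\theta)=k/c_p$, evaluated at $v=R\theta/p_*$. Let $\Theta=\Theta(x/\sqrt t)$ be the monotone self-similar solution of $\Theta_t=(D(\Theta)\Theta_x)_x$ with limits $\theta_*$ and $\theta^*$. It exists for all $\theta_*,\theta^*>0$ \cite{DP77}. As in \cite{HXY08}, set
\[
W^C=\Big(\frac{R\Theta}{p_*},\ u_*+\frac{R}{p_*}D(\Theta)\Theta_x,\ \Theta\Big).
\]
In the variable $\xi=x/\sqrt t$ we have $(D\Theta')'=-\xi\Theta'/2$, so all derivatives of $\Theta$ have Gaussian decay. This gives the next lemma.

\begin{lemma}\label{lem:contact}
The wave $W^C$ has pressure $p_*$ and satisfies $p_*u^C_x=R\Theta_t$ and $q^C_x=c_p\Theta_t$. It differs from $W_*$ for $x\le0$, and from $W^*$ for $x\ge0$, by $O(e^{-c_0x^2/t})$. Moreover $W^C_t=\cF(W^C)+\cR^C$ with $\cR^C_1=0$, and
\[
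t^{1/2}|W^C_x|+t\big(|W^C_{xx}|+|W^C_t|+|u^C_x|\big)+t^{3/2}|\cR^C|\le Ce^{-c_0x^2/t}.
\]
\end{lemma}

\subsection{Rarefaction wave}
Let $w_l\le w_r$ be the speeds of the edges of an $i$-rarefaction. Solve $w_t+ww_x=0$ with $w(0,x)=\frac{w_r+w_l}2+\frac{w_r-w_l}2\tanh x$. Define $W_i^R$ as the point of the rarefaction curve where $\lambda_i=w$.

\begin{lemma}[\cite{MN86}]\label{lem:rare}
The wave $W^R=W_i^R$ solves the Euler system, $u^R_x\ge0$, and
\[
|W^R_t|+|W^R_x|+|W^R_{xx}|+\|W^R_x\|^2+\|W^R_{xx}\|_{L^1}\le C/t .
\]
When $x/t$ is at a fixed positive distance from $[w_l,w_r]$, the difference between $W^R$ and the adjacent end state is $O(e^{-c(t+|x|)})$, and so are its derivatives. The difference between $W^R$ and the exact fan tends to zero uniformly in $x$ as $t\to\infty$.
\end{lemma}

\section{A priori estimate and proof of the main theorem}\label{sec:ap}

\subsection{Local existence of solutions}
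Let the data be an $H^1$ perturbation of $\bW$, with $v$ and $\theta$ bounded below by positive constants. Then \eqref{NSF} has a unique solution with
\begin{equation}\label{class}
\Phi\in C([t_0,T];H^1),\qquad \hP\in L^2(t_0,T;H^2),
\end{equation}
and the lifespan depends only on the $H^1$ norm and the lower bounds. This is the standard iteration; see \cite{K83,KVW25}. It closes in $H^1$ for variable $\mu$ and $\kappa$ because every term quadratic in first derivatives contains $u_x$ or $\theta_x$, and these lie in $L^4_tL^\infty_x$. Formal computations below that involve $\phi_{xx}$ or mixed derivatives are justified by mollification.

\subsection{Construction of shifts}
For $i\in\cI$ we solve
\begin{equation}\label{shift}
\dot X_i(t)=-\int_\R\tW_i'(y_i)\cdot\Phi(t,x)\,dx,\qquad X_i(t_0)=0 .
\end{equation}
The right side is bounded, continuous in $t$ and locally Lipschitz in the shifts. Thus the shifts exist as long as $W$ does. Put
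\[
\varpi(t,x)=\frac1te^{-c_0x^2/t}+\sum_{i\in\cI}e^{-c_0|y_i|}.
\]
Then
\begin{equation}\label{Xdot}
|\dot X_i|\le C\|\Phi\|_{L^\infty},\qquad |\dot X_i|^2\le C\int\varpi|\Phi|^2dx .
\end{equation}

\subsection{A priori estimate}
Define
\[
N^2=\sup_{[t_0,T]}\|\Phi\|^2_{H^1}+\int_{t_0}^T\Big(\|\Phi_x\|^2+\|\hP_{xx}\|^2+\int\varpi|\Phi|^2dx\Big)dt,\qquad I^2=\|\Phi_0\|_{H^1}^2+t_0^{-1/2}.
\]

\begin{proposition}\label{prop:main}
Under the hypotheses of Theorem \ref{thm:main} there are $\e,T_0,C>0$ such that the following holds. If $t_0\ge T_0$, and a solution of class \eqref{class} with the shifts \eqref{shift} satisfies
\begin{equation}\label{small}
\sup_{[t_0,T]}\|\Phi\|_{H^1}\le\e,
\end{equation}
then $N+\|\Phi_t\|_{L^2(t_0,T;L^2)}\le CI$.
\end{proposition}

\subsection{Conclusion}
Choose $\e_0$ and enlarge $T_0$ so that $CI\le\e/2$. Local existence and Proposition \ref{prop:main} then continue the solution for all time, and \eqref{mainest} follows with the help of \eqref{Xdot}.

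Since $\Phi_t\in L^2L^2$ and $\Phi\in L^\infty H^1$, the function $t\mapsto\|\Phi(t)\|_{L^\infty}$ is uniformly continuous. It belongs to $L^4(t_0,\infty)$, because $\|\Phi\|_{L^\infty}^2\le2\|\Phi\|\|\Phi_x\|$. Hence it tends to zero. Together with \eqref{Xdot}, this proves \eqref{asym} and Theorem \ref{thm:main}.

\section{Zeroth Order Estimates}\label{sec:zero}

We assume the hypotheses of Proposition \ref{prop:main}, with $\e$ small and $t_0$ large. Double integrals and $L^2L^2$ norms are taken over $(t_0,T)\times\R$.

A quantity $Q$ is called \emph{negligible} if for every $\delta>0$ there is $C_\delta$ such that
\[
|Q|\le\delta N^2+C_\delta I^2
\]
whenever $\e$ is small enough and $t_0$ is large enough, depending on $\delta$ but not on $T$ or the solution. A function $n(t,x)$ is negligible if $\iint|n|^2$ is negligible. In that case $\iint|n||n'|$ is negligible for every $n'$ with $\|n'\|_{L^2L^2}\le C(N+I)$. For functions of time, we write $F\preceq G$ if $\int_{t_0}^t(F-G)\,ds$ is bounded above by a negligible quantity, uniformly in $t\le T$. The aim of this section is the following lemma.

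\begin{lemma}\label{lem:zero}
The quantity $\sup_{[t_0,T]}\|\Phi\|^2+\iint\big(|\hP_x|^2+\varpi|\Phi|^2\big)$ is negligible.
\end{lemma}

\subsection{Wave interaction estimates}
Fix $c_*>0$ such that $4c_*$ is smaller than $|\lambda_1(W_*)|$, $\lambda_3(W^*)$ and each $|\sigma_i|$. Choose smooth functions $\chi_1,\chi_2,\chi_3\ge0$ of $x/t$ with $\sum\chi_j^2=1$ and the following properties. The function $\chi_2$ is nonincreasing in $|x|/t$, equals $1$ for $|x|\le c_*t$, and vanishes for $|x|\ge2c_*t$. The functions $\chi_1$ and $\chi_3$ are supported in $x<0$ and $x>0$, respectively. Their first derivatives are $O(1/t)$, and $(\chi_2)_t\ge0$.

By \eqref{Xdot}, $|X_i(t)|\le C\e t$. Hence Lemmas \ref{lem:shock}--\ref{lem:rare} give
\begin{equation}\label{inter}
|\pa_x^n(\bW-W_j)|\le Ce^{-c(t+|x|)}\quad\text{on }\operatorname{supp}\chi_j,\qquad n\le2,
\end{equation}
and
\begin{equation}\label{res}
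\bW_t=\cF(\bW)-\sum_{i\in\cI}\dot X_i\tW_i'+\cR,\qquad \cR_1=0,\qquad\|\cR\|_{L^1}+\|\cR\|\le C/t .
\end{equation}

The integrals over $(t_0,T)\times\R$ of the following densities are negligible:
\begin{equation}\label{list}
\begin{gathered}
(\e+t^{-1/2})\big(|\Phi_x|^2+|\hP_{xx}|^2+\varpi|\Phi|^2\big),\qquad t^{-3/2}|\Phi|^2,\qquad t^{-1}|\Phi||\Phi_x|,\\
t^{-1/2}|\Phi|^2|\Phi_x|,\qquad|\Phi_x|^2|\hP_x|^2,\qquad|\cR|^2,\qquad|\cR||\Phi| .
\end{gathered}
\end{equation}
This is immediate for the first line and for $|\cR|^2$. For the others we use \eqref{small} and $\|g\|_{L^\infty}^2\le2\|g\|\|g_x\|$:
\begin{gather*}
\iint t^{-1/2}|\Phi|^2|\Phi_x|\le C\int t^{-1/2}\|\Phi\|^{3/2}\|\Phi_x\|^{3/2}dt\le C\e N^2,\qquad\iint|\Phi_x|^2|\hP_x|^2\le C\e^2N^2,\\
\iint|\cR||\Phi|\le C\int t^{-1}\|\Phi\|^{1/2}\|\Phi_x\|^{1/2}dt\le Ct_0^{-1/4}N .
\end{gather*}

Introduce the matrices
\[
A=\begin{pmatrix}0&-1&0\\-p/v&0&R/v\\0&p/c_v&0\end{pmatrix},\qquad \mathbf B=\operatorname{diag}\Big(0,b,\frac k{c_v}\Big),\qquad S=\operatorname{diag}\Big(\frac pv,1,\frac{c_v}\theta\Big).
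\]
The product $SA$ is symmetric. The perturbation solves
\begin{equation}\label{pert}
\begin{gathered}
\Phi_t+A(\bW)\Phi_x-\mathbf B(\bW)\Phi_{xx}=\sum_{i\in\cI}\dot X_i\tW_i'+(0,\hat f),\\
\hat f=\mathbf C\Phi+O\big(|\bW_x||\Phi_x|+(|\bW_{xx}|+|\bW_x|^2)|\Phi|\big)+n .
\end{gathered}
\end{equation}
Here $\mathbf C\Phi$ consists of the last two components of $-(A'(\bW)\Phi)\bW_x$. The function $n$ collects $\cR$ and the nonlinear terms, which are
\[
O\big(|\Phi||\Phi_x|+|\Phi||\hP_{xx}|+|\Phi_x||\hP_x|+|\bW_x||\Phi|^2\big).
\]
So $n$ is negligible. In particular,
\begin{equation}\label{Phit}
\|\Phi_t\|_{L^2L^2}\le C(N+I).
\end{equation}

\noindent$\bullet$ Notation. When working on the support of $\chi=\chi_j$, we use the single wave $W_j$ as reference state, and we write $\bW$ and $\Phi$ for $W_j$ and $W-W_j$. By \eqref{inter}, this changes our estimates only by negligible terms. Equation \eqref{pert} then holds with the shift and the residual of that wave alone.

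\subsection{Relative entropy method}
With $\Lambda(s)=s-1-\ln s$, let
\[
\cE=R\bar\theta\Lambda(v/\bar v)+c_v\bar\theta\Lambda(\theta/\bar\theta)+\tfrac12\psi^2=\tfrac12S(\bW)\Phi\cdot\Phi+O(|\Phi|^3).
\]
Write $\delta\tau=\tau-\bar\tau$ and $\delta q=q-\bar q$. If $\bW_t=\cF(\bW)+\rho$, then
\begin{equation}\label{RE}
\cE_t+\Big((p-\bar p)\psi-\psi\,\delta\tau-\frac\zeta\theta\delta q\Big)_x+\mathcal G+\mathcal D=-\frac{\bar p\phi}v\rho_1-\psi\rho_2-\frac{c_v\zeta}\theta\rho_3,
\end{equation}
where
\begin{align*}
\mathcal G&=\frac{\bar p\,\bar v_t\phi^2}{v\bar v}-R\bar\theta_t\Lambda\Big(\frac v{\bar v}\Big)+c_v\bar\theta_t\Big[\frac{\zeta^2}{\theta\bar\theta}-\Lambda\Big(\frac\theta{\bar\theta}\Big)\Big]+\frac{\bar u_x\zeta(p-\bar p)}\theta,\\
\mathcal D&=\psi_x\delta\tau+\Big(\frac\zeta\theta\Big)_x\delta q-\frac\zeta\theta(\tau u_x-\bar\tau\bar u_x)\\
&=\bar b\psi_x^2+\frac{\bar k}{\bar\theta}\zeta_x^2+O\big(|\Phi||\hP_x|^2+|\bW_x||\Phi||\hP_x|+|\bW_x|^2|\Phi|^2\big).
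\end{align*}
To obtain \eqref{RE}, multiply the equations for $\phi$, $\psi$ and $c_v\zeta$ by $\bar p\phi/v$, $\psi$ and $\zeta/\theta$, and use $p-\bar p=(R\zeta-\bar p\phi)/v$.

For each $j=1,2,3$ we shall find a functional $E_j$, comparable to $\|\chi_j\Phi\|^2$, such that
\begin{equation}\label{sector}
\frac{dE_j}{dt}+c\int\chi_j^2\big(|\hP_x|^2+\varpi|\Phi|^2\big)dx\preceq\mathcal T_j:=\int\big[(\chi_j^2)_t\,\cE+(\chi_j^2)_x(p-\bar p)\psi\big]dx .
\end{equation}
On $\operatorname{supp}\chi_j$, the parts of $\varpi$ that belong to the other waves are exponentially small and may be ignored. The terms where $(\chi_j^2)_x$ meets a viscous flux are covered by \eqref{list}.

\subsection{Rarefaction waves}
Here $\bar v_t=\bar u_x\ge0$ and $c_v\bar\theta_t=-\bar p\bar u_x$. Therefore, as in \cite{NYZ04},
\[
\mathcal G=\frac{\bar p\,\bar u_x}2\Big[\gamma\frac{\phi^2}{\bar v^2}+\Big(\frac\phi{\bar v}-\frac\zeta{\bar\theta}\Big)^2+O(|\phi|^3+|\zeta|^3)\Big]\ge0 .
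\]
Since $|\bW_x|\le C/t$, the error terms in $\mathcal D$ and the right side of \eqref{RE} are covered by \eqref{list}. Thus \eqref{sector} holds with $E_j=\int\chi_j^2\cE\,dx$.

\subsection{Shock waves}
We drop the index and use the coordinate $y=x-\sigma t-X(t)$. Let $a(y)$ be a smooth positive weight which, for $|y|\ge1$, equals a constant $a_0$ upstream and $1$ downstream. Upstream means $y<0$ for a $1$-shock and $y>0$ for a $3$-shock. Put
\[
\ell(\Psi)=\int\tW'\cdot\Psi\,dy,\qquad\tL\Psi=\cL\Psi-\ell(\Psi)\tW',\qquad\|\Psi\|_e^2=\int e^{-c_0|y|}|\Psi|^2dy,
\]
and
\[
\fB(\Psi)=-\int aS(\tW)\Psi\cdot\tL\Psi\,dy .
\]
After integration by parts, with $\widehat\Psi=(\Psi_2,\Psi_3)$,
\begin{equation}\label{Bform}
\fB(\Psi)=\int\Big[a\tilde b|\Psi_2'|^2+\frac{a\tilde k}{\tilde\theta}|\Psi_3'|^2+Q_1\Psi\cdot\widehat\Psi'+Q_0\Psi\cdot\Psi\Big]dy+\ell(\Psi)\int aS\Psi\cdot\tW'dy,
\end{equation}
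where $|Q_0|+|Q_1|\le Ce^{-2c_0|y|}$. We take \eqref{Bform} as the definition of $\fB$ whenever $\Psi'\in L^2$. The next two lemmas are proved in Section \ref{sec:lin}. The first does not use spectral stability.

\begin{lemma}\label{lem:static}
Fix $a_0$ large enough. There is $c>0$ such that for every $\delta>0$ one can find finitely many $\Gamma_m\in C_c^\infty(\R;\R^3)$ with
\[
\fB(\Psi)\ge c\big(\|\widehat\Psi'\|^2+\|\Psi\|_e^2\big)-\delta\|\Psi_1'\|^2-\sum_m|\langle\tL\Psi,\Gamma_m\rangle|^2\qquad\text{for all }\Psi\in H^1 .
\]
\end{lemma}

\begin{lemma}\label{lem:dyn}
For each fixed $\Gamma\in C_c^\infty(\R;\R^3)$, the quantity $\int_{t_0}^T|\langle\tL(\chi\Phi),\Gamma\rangle|^2dt$ is negligible.
\end{lemma}

Let $E_j=\int\chi^2a\,\cE\,dx$. We use \eqref{RE} with $\rho=-\dot X\tW'$, and note that
\begin{equation}\label{Xl}
\dot X=-\ell(\chi\Phi)+O(e^{-ct}).
\end{equation}
The terms with a derivative of $\chi$ give $\mathcal T_j$ up to a negligible error, because $a=1$ where $\chi$ varies.

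Expand the remaining terms in $(\Phi,\dot X)$. Each of them belongs to $\mathcal D$ or contains a derivative of $a$ or $\tW$. So the terms of order three and higher are bounded by $C\e(|\hP_x|^2+e^{-c_0|y|}|\Phi|^2)$.

Without the factor $\chi^2$, the quadratic terms are the derivative of $\frac12\int aS\Phi\cdot\Phi\,dy$ along the linearized flow $\Phi_t=\tL\Phi$, that is, $-\fB(\Phi)$. Moving $\chi$ inside the form costs only terms from \eqref{list}. Hence
\[
\frac{dE_j}{dt}+\fB(\chi\Phi)\preceq\mathcal T_j .
\]
Given $\delta$, apply Lemma \ref{lem:static} to $\chi\Phi$, and then Lemma \ref{lem:dyn} to each $\Gamma_m$. Since $c$ does not depend on $\delta$, we obtain \eqref{sector}.

\subsection{Contact wave}
Now $\chi=\chi_2$, $\bW=W^C$ and $\bar p=p_*$. With $r=R/c_p$, we use the variables
\[
P=\ln(p/p_*),\qquad\psi,\qquad z=\theta e^{-rP}-\Theta .
\]
The quantity $\theta e^{-rP}$ is the potential temperature: $c_p$ times its logarithm is the specific entropy, up to a constant. The norm $|(P,\psi,z)|$ is comparable to $|\Phi|$. The norms $|(P,\psi,z)_x|$ and $|\Phi_x|$ are comparable up to $O(|\Theta_x||\Phi|)$. From \eqref{NSF} and Lemma \ref{lem:contact} we get the exact equations
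\begin{align}
\psi_t+pP_x&=(\delta\tau)_x-\cR^C_2,\label{epsi}\\
P_t+\frac\gamma v\psi_x&=\frac{(\delta q)_x+\tau u_x}{c_v\theta}+\frac{\gamma\Theta_t}\theta(1-e^P),\label{eP}\\
c_pz_t&=e^{-rP}\big((\delta q)_x+\tau u_x\big)+c_p(e^{-rP}-1)\Theta_t .\label{ez}
\end{align}
Here $|\tau u_x|\le C(\psi_x^2+\bar u_x^2)$, and $\bar u_x^2$ obeys the same bounds as $\cR$ in \eqref{res}.

\smallskip
\noindent$\bullet$ Step 1 (second derivatives are negligible).
Multiply \eqref{pert} by $-(\chi^2S(\bW)\Phi_x)_x$ and integrate. The matrix $SA$ is symmetric, and the derivatives of $\chi^2S$ and $A$ are $O(t^{-1/2})$. So the convective term contributes $O(t^{-1/2})\|\Phi_x\|^2$. In the term with $\mathbf C$, move the derivative onto $\mathbf C\Phi$ and use $|\mathbf C|\le Ct^{-1/2}$ and $|\mathbf C_x|\le C/t$. The rest of $\hat f$ is negligible and is paired only with derivatives of $\hP$. Thus
\[
\frac d{dt}\int\chi^2S\Phi_x\cdot\Phi_x\,dx+c\|\chi\hP_{xx}\|^2\preceq0 .
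\]
Each of $(\delta\tau)_x$, $(\delta q)_x$ and $z_t$ is bounded by $C|\hP_{xx}|$ plus a negligible function. We conclude that
\begin{equation}\label{step1}
\sup_t\|\chi\Phi_x\|^2,\quad\chi(\delta\tau)_x,\quad\chi z_t\qquad\text{are negligible.}
\end{equation}

\smallskip
\noindent$\bullet$ Step 2 (sound leaves the layer).
Let $m=t^{-1/2}\chi^2\exp(K\arctan\xi)$, where $\xi=x/\sqrt t$. Since $d\bar v/d\xi$ has Gaussian decay, for $K$ large we have
\[
\min\{m_x,(m/\bar v)_x\}\ge\frac{c\chi^2}{t+x^2}-Ct^{-3/2},\qquad |m_x|\le \frac Ct,\qquad|m_t|\le Ct^{-3/2}.
\]
By \eqref{epsi} and \eqref{eP},
\[
\frac d{dt}\int mP\psi\,dx=\frac12\int\Big[\Big(\frac{\gamma m}{\bar v}\Big)_x\psi^2+p_*m_xP^2\Big]dx+\text{remainder}.
\]
In the remainder, integrate by parts the terms containing $(\delta\tau)_x$ and $(\delta q)_x$, and use $|\delta\tau|+|\delta q|\le C(|\Phi_x|+t^{-1/2}|\Phi|)$. They are then bounded by $C(t^{-1/2}|\Phi_x|^2+t^{-3/2}|\Phi|^2)$. Replacing $v$ and $p$ by $\bar v$ and $p_*$ costs $Ct^{-1/2}|\Phi|^2|\Phi_x|+C\e\varpi|\Phi|^2$. The terms with $m_t$, $\Theta_t$, $\tau u_x$ and $\cR^C$ are also covered by \eqref{list}. Finally $|\int mP\psi\,dx|\le Ct_0^{-1/2}\|\Phi\|^2$. Hence
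\begin{equation}\label{step2}
\iint\frac{\chi^2(P^2+\psi^2)}{t+x^2}\quad\text{is negligible.}
\end{equation}

Put $Y=\bar kz$, where $\bar k=c_pD(\Theta)$. Expanding $q=k\theta_x$ with $\theta=(\Theta+z)e^{rP}$ gives
\begin{equation}\label{dq}
\delta q=Y_x+r\bar k\Theta P_x+n_1,\qquad\delta\tau=\bar b\psi_x+n_2,
\end{equation}
where $|n_1|\le C(|\Theta_x||P|+|\Theta_x||\Phi|^2+|\Phi||\Phi_x|)$ and $|n_2|\le C|\Phi|(|\psi_x|+t^{-1})$. By \eqref{step2}, both $\chi n_1$ and $\chi n_2$ are negligible.

\smallskip
\noindent$\bullet$ Step 3 (the acoustic energy).
The relative entropy splits exactly as $\cE=\mathcal A+\mathcal S$, with
\[
\mathcal A=\tfrac12\psi^2+c_v\theta+p_*v-c_p\theta e^{-rP},\qquad\mathcal S=c_p\big(z-\Theta\ln(1+z/\Theta)\big).
\]
Since $p_*v=R\theta e^{-P}$, the function $\mathcal A$ is comparable to $\psi^2+P^2$. Also $\mathcal S$ is comparable to $z^2$. From \eqref{NSF}, \eqref{epsi} and \eqref{ez},
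\[
\mathcal A_t+((p-p_*)\psi)_x=\psi\big((\delta\tau)_x-\cR^C_2\big)+(1-e^{-rP})\big((\delta q)_x+\tau u_x\big)+c_p\Theta_t\big[1-e^{-rP}-r(e^P-1)\big].
\]
The last term is $O(|\Theta_t|P^2)$, so \eqref{step2} applies to it. Multiply by $\chi^2$, integrate by parts and use \eqref{dq}. We get
\begin{equation}\label{ac}
\frac d{dt}\int\chi^2\mathcal A+\int\chi^2\big(\bar b\psi_x^2+r^2\bar k\Theta P_x^2+rP_xY_x\big)\preceq\int\big[(\chi^2)_t\mathcal A+(\chi^2)_x(p-p_*)\psi\big].
\end{equation}

The time integral of the cross term $P_xY_x$ is negligible. Indeed, $p_*P_x=p_x+O(\e|P_x|)$, and by \eqref{epsi}
\[
\int\chi^2Y_xp_x=-\frac d{dt}\int\chi^2Y_x\psi+\int\Big[(\chi^2)_tY_x\psi-(\chi^2\psi)_xY_t+\chi^2Y_x\big((\delta\tau)_x-\cR^C_2\big)\Big].
\]
Here $|Y_x|\le C(|\Phi_x|+|\Theta_x||\Phi|)$ and $|Y_t|\le C(|z_t|+t^{-1}|\Phi|)$. So every term on the right, including the boundary term in time, is negligible by \eqref{step1} and \eqref{list}.

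\smallskip
\noindent$\bullet$ Step 4 (the entropy wave).
We need a weight for the linearized diffusion equation. The identity behind it is the classical ground state transform.

\begin{lemma}\label{lem:weight}
There is a function $M(t,x)$ with $c\le M\le C$ and $|M_x|\le C(t+x^2)^{-1/2}$ such that every compactly supported $H^1$ solution of $Z_t=(D(\Theta)Z)_{xx}+F$ satisfies
\[
\frac d{dt}\int MZ^2dx+c\int\Big(Z_x^2+\frac{Z^2}{t+x^2}\Big)dx\le2\int MZF\,dx .
\]
\end{lemma}

\begin{proof}
Regard $D$ as a function of $\xi$, and solve
\[
(DV')'+\tfrac12\xi V'-\tfrac14V=0,\qquad V(0)=0,\quad V'(0)=1 .
\]
At a zero of $V'$ nearest to the origin, $(DV')'=V/4$ would have the wrong sign. Hence $V'>0$.

For $\xi>0$ the function $w=DV'/V$ is positive and solves
\[
w'+\frac{\xi w}{2D}=\frac14-\frac{w^2}D .
\]
Therefore $w=O(\xi^{-1})$ as $\xi\to\infty$. Then $w_1=w-D/(2\xi)$ satisfies $w_1'+\xi w_1/(2D)=O(\xi^{-2})$, so $w_1=O(\xi^{-3})$. It follows that $V$ is comparable to $\xi^{1/2}$, that $V'$ is comparable to $\xi^{-1/2}$, and that $(DV')'=-V\xi w_1/(2D)=O(\xi^{-3/2})$. The same argument applies as $\xi\to-\infty$.

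Thus $g=t^{-1/4}V'(\xi)$ solves $g_t=(Dg)_{xx}$, is comparable to $(t+x^2)^{-1/4}$, and satisfies $|g_x|\le Cg\,(t+x^2)^{-1/2}$. With $K=4+3\max D$, the function $h=(Kt+x^2)^{-1/4}$ satisfies
\[
h_t+Dh_{xx}\le-\frac h{Kt+x^2}.
\]
Set $M=h/g$. Multiply the identity
\[
\Big(\frac{Z^2}g\Big)_t=\Big(\frac{DZ^2}g\Big)_{xx}-\frac{2D}g\Big(Z_x-\frac{g_x}gZ\Big)^2+\frac{2ZF}g
\]
by $h$ and integrate. The bound on $g_x/g$ gives the assertion.
\end{proof}

By \eqref{ez} and \eqref{dq},
\[
z_t=(Dz)_{xx}+(rD\Theta P_x+n_3)_x+n_4,\qquad|n_4|\le C\big(|P_x||\delta q|+\psi_x^2+\bar u_x^2+|\Theta_t||P|\big),
\]
where $\chi n_3$ is negligible. By \eqref{list} and \e\hspace{0pt}-smallness of $z$, together with \eqref{step2}, the integral $\iint\chi^2|z||n_4|$ is negligible.

Apply Lemma \ref{lem:weight} to $Z=\chi z$. Integrate the divergence term by parts and use Young's inequality. The terms with $\chi_x$ or $\chi_{xx}$ are covered by \eqref{list}. We obtain
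\begin{equation}\label{ent}
\frac d{dt}\int\chi^2Mz^2+c\int\chi^2\Big(z_x^2+\frac{z^2}{t+x^2}\Big)\preceq\int(\chi^2)_tMz^2+C\int\chi^2P_x^2 .
\end{equation}
Fix $\e_1>0$ so small that $\e_1Mz^2\le\mathcal S$, and that $\e_1$ times the last term of \eqref{ent} is absorbed by the left side of \eqref{ac}. Add $\e_1$ times \eqref{ent} to \eqref{ac}. Since $(\chi^2)_t\ge0$ and $\mathcal A+\mathcal S=\cE$, the right side is at most $\mathcal T_2$. Together with \eqref{step2}, this proves \eqref{sector} for
\[
E_2=\int\chi^2\big(\mathcal A+\e_1Mz^2\big)dx .
\]

\subsection{Proof of Lemma \ref{lem:zero}}
We have $\sum\chi_j^2=1$. Where two cutoffs overlap, the reference states agree up to the error \eqref{inter}. Hence $|\sum_j\mathcal T_j|\le Ce^{-ct}$. Summing \eqref{sector} over $j$ and integrating in time proves the lemma. \qed

\section{Higher Order Estimates}\label{sec:high}

The next lemma is a linear statement, independent of Section \ref{sec:zero}, and we use it again in Section \ref{sec:lin}. As in \cite{G86,MZ04}, a weight that decreases along particle paths compensates for the large coefficients inside the shocks. Put $e_S=\sum_{i\in\cI}e^{-2c_0|y_i|}$.

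\begin{lemma}\label{lem:high}
Let $\bW$ be either the composite wave, with $|\dot X_i|$ small and $t$ large, or a single profile $\tW(x-\sigma t)$. Suppose that
\[
\Phi_t+A(\bW)\Phi_x-\mathbf B(\bW)\Phi_{xx}=(f_1,f_2,f_3),\qquad|f_2|+|f_3|\le Ce_S|\Phi_x|+f_* .
\]
Then there is a quadratic form $\mathcal Q$ with $c\|\Phi_x\|^2-C\|\Phi\|^2\le\mathcal Q(\Phi)\le C\|\Phi\|_{H^1}^2$ and
\[
\frac{d\mathcal Q}{dt}+c\big(\|\phi_x\|^2+\|\hP_{xx}\|^2\big)\le C\Big(\|\hP_x\|^2+\int e_S|\Phi|^2dx+\|f_1\|_{H^1}^2+\|f_*\|^2\Big).
\]
For a single profile, the coefficients of $\mathcal Q$ depend only on $y$.
\end{lemma}

\begin{proof}
Let
\[
\alpha=\exp\Big(K\sum_{i\in\cI}\operatorname{sgn}(\sigma_i)\int_0^{y_i}e^{-2c_0|s|}ds\Big).
\]
This weight is bounded above and below, $\alpha_t\le-cKe_S\alpha$, and $|\alpha_t|+|\alpha_x|\le CKe_S\alpha$. Multiply the second equation by $-\alpha\phi_x$ and use $\phi_t=\psi_x+f_1$. This gives
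\begin{multline*}
\frac d{dt}\int\alpha\Big(\frac{\bar b}2\phi_x^2-\phi_x\psi\Big)+\int\Big(\frac{\alpha\bar p}{\bar v}-\frac{(\alpha\bar b)_t}2\Big)\phi_x^2\\
=\int\Big[\frac{\alpha R}{\bar v}\zeta_x\phi_x-\alpha_t\phi_x\psi+(\alpha\psi)_x(\psi_x+f_1)+\alpha\bar b\phi_xf_{1x}-\alpha\phi_xf_2\Big].
\end{multline*}
We have $|\bar b_t|\le C(e_S+1/t)$, and the term $1/t$ is absent for a single profile. For $K$ large, the term $-\alpha_t\bar b\phi_x^2/2$ therefore absorbs all the terms $C\alpha e_S\phi_x^2$, including the one from $f_2$. With $K$ fixed, Young's inequality gives the estimate for $\|\phi_x\|^2$.

Multiplying the last two equations by $-\hP_{xx}$ gives
\[
\frac d{dt}\|\hP_x\|^2+c\|\hP_{xx}\|^2\le C\big(\|\Phi_x\|^2+\|f_*\|^2\big).
\]
Add a small multiple of this inequality to the previous one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By \eqref{pert} and \eqref{Xdot}, Lemma \ref{lem:high} applies with
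\[
\|f_1\|_{H^1}^2+\|f_*\|^2\le C\int\varpi|\Phi|^2dx+\|n\|^2
\]
for a negligible function $n$. Integrate in time and use Lemma \ref{lem:zero}. It follows that $N^2$ is negligible. Taking $\delta=1/2$ in the definition gives $N\le CI$, and \eqref{Phit} completes the proof.
\end{proof}

\section{Linear estimates for a single shock}\label{sec:lin}

By reflection it suffices to treat a $1$-shock. Thus $\sigma<0$, the upstream state is $W_-$, and the downstream state is $W_*$.

\subsection{Proof of Lemma \ref{lem:static}}
Let $\mathcal H$ be the Hilbert space of $\Psi\in H^1_{\rm loc}$ with $\Psi'\in L^2$, normed by $\|\Psi'\|^2+\|\Psi\|_e^2$. Its elements grow at most like $|y|^{1/2}$, so $\|\cdot\|_e$ is a compact norm on $\mathcal H$. Let $\mathcal K=\{\Psi\in\mathcal H:\tL\Psi=0\}$.

\smallskip
\noindent$\bullet$ Step 1 (stationary solutions).
Let $\Psi\in\mathcal K$ and put $\varsigma=-\ell(\Psi)$, so that $\cL\Psi+\varsigma\tW'=0$. In conservative variables, this equation is the $y$-derivative of the linearization of \eqref{profile}, with $\varsigma$ the variation of $\sigma$. Integrate once and eliminate $\Psi_1$. We obtain a linear planar system for $\widehat\Psi$, whose coefficients and source converge exponentially. By Lemma \ref{lem:shock}, the limiting matrices are hyperbolic.

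Since $\Psi$ grows subexponentially, it converges exponentially to limits $\Psi_-$ and $\Psi_*$ at $-\infty$ and $+\infty$, and $\Psi'\to0$. The triple $(\Psi_-,\Psi_*,\varsigma)$ satisfies the linearized Rankine--Hugoniot relations. Because $\sigma$ is not an eigenvalue of $A(W_*)$, the pair $(\Psi_-,\varsigma)$ determines $\Psi_*$ linearly.

Suppose that $(\Psi_-,\varsigma)=0$. Then $\Psi_*=0$, and $\Psi$ is a solution of the linearized profile equation that decays at the saddle. So $\Psi$ is a multiple of $\tW'$. Since $\ell(\Psi)=0$ and $\ell(\tW')>0$, we get $\Psi=0$. Thus $\Psi\mapsto(\Psi_-,\varsigma)\in\R^4$ is injective on $\mathcal K$.

\smallskip
\noindent$\bullet$ Step 2 (positivity on $\mathcal K$).
Repeat the integration by parts that led to \eqref{Bform}, now keeping the boundary terms. For $\Psi\in\mathcal K$ it gives
\begin{equation}\label{flux}
2\fB(\Psi)=a_0\,S(A-\sigma)\big|_{W_-}\Psi_-\cdot\Psi_--S(A-\sigma)\big|_{W_*}\Psi_*\cdot\Psi_* .
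\end{equation}
The first form is positive definite, because $\sigma<\lambda_1(W_-)$.

Consider the second form when $\Psi_-=0$. Let $[\,\cdot\,]$ denote the downstream value minus the upstream value, and normalize $u_*=0$ by Galilean invariance. The Rankine--Hugoniot relations give $[c_v\theta+u^2/2]=-p_-[v]$. Their linearization therefore reads
\[
(A(W_*)-\sigma)\Psi_*=\varsigma\,\big([v],\ [u],\ -p_-[v]/c_v\big).
\]
Also $\Psi_*=-\varsigma\,(\dot v,\dot u,\dot\theta)$, where the dot is the derivative of the downstream state along the shock curve of $W_-$ with respect to $|\sigma|$. Hence
\[
-S(A-\sigma)\big|_{W_*}\Psi_*\cdot\Psi_*=\varsigma^2\Big(\frac{p_*}{v_*}[v]\dot v+[u]\dot u-\frac{p_-}{\theta_*}[v]\dot\theta\Big).
\]
Along the shock curve, with $\mathsf M=\sigma/\lambda_1(W_-)>1$,
\[
\frac{v_*}{v_-}=\frac{\gamma-1+2\mathsf M^{-2}}{\gamma+1},\qquad[u]=|\sigma|[v],\qquad[p]=-\sigma^2[v],\qquad c_v[\theta]=-\frac{p_-+p_*}2[v].
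\]
So $[v]$, $\dot v$, $[u]$ and $\dot u$ are negative, while $\dot\theta$ is positive. All three terms in the bracket are positive, whatever the strength of the shock.

It follows that \eqref{flux} is a positive definite form in $(\Psi_-,\varsigma)$ when $a_0$ is large. Fix such an $a_0$. Then $\fB$ is positive definite on the finite-dimensional space $\mathcal K$.

\smallskip
\noindent$\bullet$ Step 3 (compactness).
Choose $c>0$ so small that
\[
\fB_c(\Psi)=\fB(\Psi)-c\big(\|\widehat\Psi'\|^2+\|\Psi\|_e^2\big)
\]
is still positive definite on $\mathcal K$, and that $2c<\min\{a\tilde b,a\tilde k/\tilde\theta\}$ on $\R$. Given $\delta>0$, the form $\fB_c(\Psi)+\delta\|\Psi_1'\|^2$ is the sum of a form equivalent to $\|\Psi'\|^2$ and a weakly continuous form on $\mathcal H$.

Let $(\Gamma_m)$ be a sequence of test functions that separates distributions. Suppose that for every $n$ there is a unit vector $\Psi^n\in\mathcal H$ with
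\[
\fB_c(\Psi^n)+\delta\|(\Psi_1^n)'\|^2+n\sum_{m\le n}|\langle\tL\Psi^n,\Gamma_m\rangle|^2<0 .
\]
Any weak limit $\Psi$ belongs to $\mathcal K$ and satisfies $\fB_c(\Psi)\le0$, so $\Psi=0$. Then $\|\Psi^n\|_e$ and the weakly continuous part tend to zero. The displayed inequality now forces $\|(\Psi^n)'\|\to0$, which is a contradiction. So the opposite inequality holds for some $n$, and we absorb the factor $n$ into the $\Gamma_m$. \qed

\subsection{Resolvent estimate}

\begin{lemma}\label{lem:res}
Let $\tW$ be spectrally stable. Then $\tL$ generates a strongly continuous semigroup on $L^2$, and
\[
\|(\lambda-\tL)^{-1}\|_{L^2\to L^2}\le C(1+|\lambda|^{-2})\qquad\text{for }\re\lambda\ge0,\ \lambda\ne0 .
\]
\end{lemma}

\begin{proof}
Since $\cL\tW'=0$, for these $\lambda$ we have
\[
(\lambda-\tL)^{-1}F=G-\frac{\ell(G)}{\lambda+\ell(\tW')}\tW',\qquad G=(\lambda-\cL)^{-1}F .
\]
So the resolvent exists and is locally bounded. By \eqref{Bform},
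\begin{equation}\label{gard}
\fB(\Psi)\ge c\|\widehat\Psi'\|^2-C\|\Psi\|^2,
\end{equation}
and the Lumer--Phillips theorem gives the semigroup. It remains to treat large and small $|\lambda|$. We extend quadratic forms to complex functions by adding their values on the real and imaginary parts.

Let $(\lambda-\tL)\Psi=F$, and suppose first that $F_1\in H^1$. Put
\[
\|F\|_*=\|F\|+\|F_1'\|,\qquad J=\|\Psi'\|^2+\|\widehat\Psi''\|^2+\|\Psi\|_e^2 .
\]
Then $\|\tL\Psi\|^2\le CJ$. Apply Lemma \ref{lem:high} to $e^{\lambda t}\Psi(x-\sigma t)$, and test the resolvent equation with $aS\Psi$. This gives
\begin{gather}
J\le C\big(\re\lambda\,\|\Psi\|^2+\|\widehat\Psi'\|^2+\|\Psi\|_e^2+\|F\|_*^2\big),\label{r1}\\
c\re\lambda\,\|\Psi\|^2+\fB(\Psi)\le C\|F\|\|\Psi\| .\label{r2}
\end{gather}
The equation itself gives
\begin{equation}\label{r3}
|\lambda|^2\|\Psi\|^2\le C(J+\|F\|^2).
\end{equation}

From \eqref{gard}, \eqref{r1} and \eqref{r2} we get $J\le C(\|\Psi\|^2+\|F\|_*^2)$. For large $|\lambda|$, \eqref{r3} then yields $\|\Psi\|\le C\|F\|_*/|\lambda|$.

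For small $|\lambda|$, use Lemma \ref{lem:static} in \eqref{r2}, and note that $|\langle\tL\Psi,\Gamma_m\rangle|\le C_\delta(|\lambda|\|\Psi\|_e+\|F\|)$. With \eqref{r1} this gives
\[
J\le(C\delta+C_\delta|\lambda|^2)J+C_\delta\|F\|_*^2+C\|F\|\|\Psi\| .
\]
Fix $\delta$ small and take $|\lambda|$ small. Then \eqref{r3} yields $\|\Psi\|\le C|\lambda|^{-2}\|F\|_*$.

For general $F\in L^2$, subtract $(\phi_0,0,0)$ from $\Psi$, where $\phi_0=(1-\sigma\pa_y)^{-1}F_1\in H^1$. The first component of the new source is $(1-\lambda)\phi_0$ plus a multiple of $\tilde v'$. So its $\|\cdot\|_*$ norm is at most $C(1+|\lambda|)\|F\|$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:dyn}}
We work in the coordinates $(t,y)$, and $\|\cdot\|_T$ denotes the $L^2$ norm over $(t_0,T)$ or over $(t_0,T)\times\R$. We shall choose a small number $\omega$, then a large number $L$, and finally $\e$ and $t_0$.

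\smallskip
\noindent$\bullet$ Step 1 (localization).
Let $\varrho$ be a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\Psi=\varrho(y/L)\Phi$. For $t_0$ large, $\chi=1$ on $|y|\le2L$. On that set,
\[
\Phi_t=\cL\Phi+\dot X\tW'+\dot X\Phi_y+\text{nonlinear terms},
\]
and the last two contributions are negligible. Therefore
\[
\Psi_t=\tL\Psi+F,\qquad F=F^0+F^1+F^2,
\]
where the three parts are as follows.
\begin{itemize}
\item $F^0$ is negligible. It also contains the exponentially small error from \eqref{Xl}.
\item $F^1=L^{-1}\mathbf c_L(y)\Phi$ is the zeroth order part of the commutator of $\cL$ with the cutoff. The matrix $\mathbf c_L$ is independent of time, is bounded uniformly in $L$, and is supported in $L\le|y|\le2L$.
\item $F^2$ consists of the first order part of the commutator, which is $O(|\hP_y|/L)$, and of the commutator with the rank-one term, whose norm is $O(e^{-c_0L}\|\Phi\|_e)$. Thus $\|F^2\|_T\le C(N+I)/L$.
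\end{itemize}
Moreover, the $L^2$ norm of $\Phi_t$ over $(t_0,T)\times\{|y|\le2L\}$ is at most $C(N+I)$, with $C$ independent of $L$.

\smallskip
\noindent$\bullet$ Step 2 (a causal filter).
Define
\[
(Hg)(t)=g(t)-\omega\int_{t_0}^te^{-\omega(t-s)}g(s)\,ds .
\]
Its Laplace symbol is $\lambda/(\lambda+\omega)$, so $\|Hg\|_T\le\|g\|_T$. Integration by parts gives
\[
Hg=e^{-\omega(t-t_0)}g(t_0)+\int_{t_0}^te^{-\omega(t-s)}g_t(s)\,ds .
\]
Consequently,
\begin{equation}\label{filter}
\|Hg\|_T\le C_\omega\big(\|g(t_0)\|+\|g_t\|_T\big),\qquad\|(1-H)g_t\|_T\le\omega\|g\|_T+C_\omega\|g(t_0)\| .
\end{equation}
In particular, $\|HF^1\|_T\le C_\omega(N+I)/L$.

By Lemma \ref{lem:res}, the symbol $\lambda^2(\lambda+\omega)^{-2}(\lambda-\tL)^{-1}$ is analytic and bounded by $C_\omega$ on $\re\lambda>0$. Suppose that $\Xi_t=\tL\Xi+G$ and $\Xi(t_0)=0$. Extending $G$ by zero after $T$ and applying the Paley--Wiener theorem, we get
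\begin{equation}\label{PW}
\|H^2\Xi\|_T\le C_\omega\|G\|_T .
\end{equation}
Let $\Psi^0=e^{(t-t_0)(\tL-K)}\Psi(t_0)$, with $K$ so large that $\|\Psi^0\|_T\le C\|\Psi(t_0)\|$. The function $\Xi=H(\Psi-\Psi^0)$ has zero initial value and source $H(F+K\Psi^0)$. So \eqref{PW} gives
\begin{equation}\label{hp}
\|H^3\Psi\|_T\le C_\omega\big(I+N/L+\|F^0\|_T\big).
\end{equation}

\smallskip
\noindent$\bullet$ Step 3 (conclusion).
Take $L$ so large that $\Gamma$ is supported in $|y|<L$. Then $\langle F^1,\Gamma\rangle=0$. The function $\beta=\langle\Psi,\Gamma\rangle$ satisfies $\|\beta\|_T\le C_\Gamma(N+I)$. Writing $1=H^3+(1+H+H^2)(1-H)$, we have
\[
\langle\tL\Psi,\Gamma\rangle=\langle H^3\Psi,\tL^*\Gamma\rangle+(1+H+H^2)(1-H)\big(\beta_t-\langle F^0+F^2,\Gamma\rangle\big).
\]
Also,
\[
\langle\tL(\chi\Phi-\Psi),\Gamma\rangle=-\ell(\chi\Phi-\Psi)\langle\tW',\Gamma\rangle=O\big(e^{-c_0L}\|\chi\Phi\|_e\big).
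\]
By \eqref{filter} and \eqref{hp},
\[
\|\langle\tL(\chi\Phi),\Gamma\rangle\|_T\le C_\Gamma\,\omega N+C_{\Gamma,\omega}\big(N/L+I+\|F^0\|_T\big).
\]
Choosing the parameters in the stated order proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:conv}}
Let $\cL_iZ=\lambda Z$ with $\re\lambda>0$ and $Z\ne0$, and take $Z$ real if $\lambda$ is real. If $\lambda$ is not real, then $\re Z$ and $\operatorname{Im}Z$ are linearly independent. In both cases $\|\re(e^{\lambda s}Z)\|\ge ce^{s\re\lambda}$ for $s\ge0$.

Suppose that \eqref{mainest} holds for the data $t_0=\delta^{-4}$ and $\Phi_0=\delta\re Z(x-\sigma_it_0)$, for all small $\delta$. Use the variables $s=t-t_0$ and $y=y_i$. Then $\Phi/\delta$ is bounded in $L^\infty H^1$, $\hP_{yy}/\delta$ is bounded in $L^2L^2$, and $\dot X_i/\delta$ is bounded in $L^2(0,\infty)$.

On compact sets of $(s,y)$, the other waves contribute $O(e^{-ct_0})$ to the equation, and the nonlinear terms are $O(\delta^2)$ in $L^2$. So a subsequence converges weakly to $\Psi\in L^\infty(0,\infty;H^1)$ and $\varsigma\in L^2(0,\infty)$ with
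\[
\Psi_s=\cL_i\Psi+\varsigma(s)\tW_i',\qquad\Psi(0)=\re Z .
\]
The energy estimate \eqref{gard} gives uniqueness for this linear problem. Hence
\[
\Psi(s)=\re(e^{\lambda s}Z)+\tW_i'\int_0^s\varsigma .
\]
It follows that $\|\re(e^{\lambda s}Z)\|\le C(1+\sqrt s)$, which contradicts the exponential growth. \qed

\begin{thebibliography}{99}

\bibitem{BC25} P. Blochas and J. Cheng, Viscous destabilization for large shocks of conservation laws, arXiv:2501.01537.

\bibitem{Ch21} L. Chang, Stability of a composite wave of two separate strong viscous shock waves for 1-D isentropic Navier--Stokes system, arXiv:2109.02399.

\bibitem{C26} L. Chen, Time-decay rates toward a rarefaction-contact-shock composite wave for the one-dimensional Navier--Stokes--Fourier equations, arXiv:2611.23912.

\bibitem{DP77} C. J. van Duyn and L. A. Peletier, A class of similarity solutions of the nonlinear diffusion equation, Nonlinear Anal. 1 (1977), 223--233.

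\bibitem{Gi51} D. Gilbarg, The existence and limit behavior of the one-dimensional shock layer, Amer. J. Math. 73 (1951), 256--274.

\bibitem{G86} J. Goodman, Nonlinear asymptotic stability of viscous shock profiles for conservation laws, Arch. Ration. Mech. Anal. 95 (1986), 325--344.

\bibitem{HKK23} S. Han, M.-J. Kang and J. Kim, Large-time behavior of composite waves of viscous shocks for the barotropic Navier--Stokes equations, SIAM J. Math. Anal. 55 (2023), 5526--5574.

\bibitem{HLM10} F. Huang, J. Li and A. Matsumura, Asymptotic stability of combination of viscous contact wave with rarefaction waves for one-dimensional compressible Navier--Stokes system, Arch. Ration. Mech. Anal. 197 (2010), 89--116.

\bibitem{HM09} F. Huang and A. Matsumura, Stability of a composite wave of two viscous shock waves for the full compressible Navier--Stokes equation, Comm. Math. Phys. 289 (2009), 841--861.

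\bibitem{HXY08} F. Huang, Z. Xin and T. Yang, Contact discontinuity with general perturbations for gas motions, Adv. Math. 219 (2008), 1246--1297.

\bibitem{HKLO26} X. Huang, M.-J. Kang, H. Lee and H. Oh, Long-time dynamics toward a generic composite wave for the inflow problem of the Navier--Stokes--Fourier system, arXiv:2608.23186.

\bibitem{HL25} X. Huang and H. Lee, Time-asymptotic stability of composite wave of viscous shocks and viscous contact wave for Navier--Stokes--Fourier equations, arXiv preprint, April 2025.

\bibitem{H26} J. Humpherys, Spectral stability for strong ideal-gas shock layers, arXiv:2610.22660.

\bibitem{HLZ09} J. Humpherys, G. Lyng and K. Zumbrun, Spectral stability of ideal-gas shock layers, Arch. Ration. Mech. Anal. 194 (2009), 1029--1079.

\bibitem{HZ02} J. Humpherys and K. Zumbrun, Spectral stability of small-amplitude shock profiles for dissipative symmetric hyperbolic-parabolic systems, Z. Angew. Math. Phys. 53 (2002), 20--34.

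\bibitem{KV16} M.-J. Kang and A. Vasseur, Criteria on contractions for entropic discontinuities of systems of conservation laws, Arch. Ration. Mech. Anal. 222 (2016), 343--391.

\bibitem{KV21} M.-J. Kang and A. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math. Soc. 23 (2021), 585--638.

\bibitem{KVW23} M.-J. Kang, A. Vasseur and Y. Wang, Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier--Stokes equations, Adv. Math. 419 (2023), 108963.

\bibitem{KVW25} M.-J. Kang, A. Vasseur and Y. Wang, Time-asymptotic stability of generic Riemann solutions for compressible Navier--Stokes--Fourier equations, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{K83} S. Kawashima, Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics, Thesis, Kyoto University, 1983.

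\bibitem{KM85} S. Kawashima and A. Matsumura, Asymptotic stability of traveling wave solutions of systems for one-dimensional gas motion, Comm. Math. Phys. 101 (1985), 97--127.

\bibitem{LV11} N. Leger and A. Vasseur, Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations, Arch. Ration. Mech. Anal. 201 (2011), 271--302.

\bibitem{LZ15} T.-P. Liu and Y. Zeng, Shock waves in conservation laws with physical viscosity, Mem. Amer. Math. Soc. 234 (2015), no. 1105.

\bibitem{MZ04} C. Mascia and K. Zumbrun, Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems, Arch. Ration. Mech. Anal. 172 (2004), 93--131.

\bibitem{MN85} A. Matsumura and K. Nishihara, On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas, Japan J. Appl. Math. 2 (1985), 17--25.

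\bibitem{MN86} A. Matsumura and K. Nishihara, Asymptotics toward the rarefaction waves of the solutions of a one-dimensional model system for compressible viscous gas, Japan J. Appl. Math. 3 (1986), 1--13.

\bibitem{NYZ04} K. Nishihara, T. Yang and H. Zhao, Nonlinear stability of strong rarefaction waves for compressible Navier--Stokes equations, SIAM J. Math. Anal. 35 (2004), 1561--1597.

\bibitem{ZZ26} L. Zhang and H. Zhao, Stability of viscous shock waves of the compressible Navier--Stokes system with large initial perturbations, arXiv:2611.29329.

\end{thebibliography}

\end{document}
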